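# Entanglement and locality of lattice Bose gases without an energy gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an area law, up to logarithms, for the repulsive Bose–Hubbard model in every dimension and at every hopping strength. At finite compressibility, the entanglement of the purified Gibbs state across the boundary of any region $A$ is at most $C|\partial A|\log^3(2+\min\{\beta,|A|\})$. The previous bound for this model was linear in the inverse temperature $\beta$ and gave no information on ground states. The new bound survives at zero temperature, where it holds for almost every chemical potential, in the superfluid as well as in the Mott insulator. The same method shows that distant parts of a trap interact only weakly, and it gives an error bound for the local density approximation in all phases.

## 1. Introduction

Ultracold bosons in a deep optical lattice realize the Bose–Hubbard model and its transition between a Mott insulator and a superfluid [1,2]. In their review of this field, Barmettler and Kollath [3] rely on two locality principles. The area law explains the success of matrix product methods, and is invoked for chains away from criticality. The local density approximation (LDA) relates a trapped gas to the homogeneous phase diagram, and is used without an error estimate. The superfluid has no gap, so the usual justifications of locality do not apply to it.

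Ground-state area laws have been proved for gapped spin chains [4], gapped bosonic chains [5], and recently for gapped two-dimensional systems of finite local dimension [6]. For gapless systems, a specific heat bounded by $T^\gamma$ gives an entropy of order $l^{\,d-1+1/(1+\gamma)}$ for a cube of side $l$ [7]. Related thermodynamic bounds are derived in Ref. [8]. These exceed the area law by a power of $l$, although scaling arguments suggest much smaller values [9].

At positive temperature, the mutual information of a system with bounded interactions is $O(\beta|\partial A|)$ [10]. The factor $\beta$ has been lowered to $\beta^{2/3}$, up to logarithms [11]. For the Bose–Hubbard model, Lemm and Siebert proved the linear bound [12]. Linear bounds are also known for purified Gibbs states of spins [13]. For general Hamiltonians some power of $\beta$ is unavoidable [14], whereas simulations of critical chains show only a logarithm [15].

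Here we replace the power of $\beta$ by $\log^3\beta$ for the Bose–Hubbard model, and obtain the corresponding ground-state bound. The model is defined in Sec. 2 and the results are stated in Sec. 3. The proofs, based on the world lines of two copies of the gas, are given in Sec. 4. Open questions are collected in Sec. 5.

## 2. Basic description of the lattice gas

### 2.1 Model and thermodynamic quantities

On the torus $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with $L\ge3$ and $V=L^d$ sites, we consider

$$
H=-J\sum_{\langle xy\rangle}(b_x^\dagger b_y+b_y^\dagger b_x)+\sum_x\Big[\tfrac12 n_x(n_x-1)+(v_x-\mu)n_x\Big].
$$

Energies are measured in units of the repulsion $U$. The potential $v_x\ge0$ is arbitrary. Throughout, $0\le J\le J_0$, $\mu\le\mu_0$ and $\beta\ge1$. Positive constants $C,C',c$ depend only on $d$, $J_0$ and $\mu_0$, and may change from line to line. Distances are taken in the maximum norm. The set of bonds joining $A$ to its complement $B$ is denoted by $\partial A$.

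We write $Z=\operatorname{tr}e^{-\beta H}$, $F=-\beta^{-1}\log Z$ and $p=-F/V$. The compressibility at resolution $0<\lambda\le1$ is

$$
\kappa(\lambda)=\frac{p(\mu+\lambda)+p(\mu-\lambda)-2p(\mu)}{\lambda^2}.
$$

It is a weighted mean of $p''$ over $[\mu-\lambda,\mu+\lambda]$.

### 2.2 Entanglement of the Gibbs state

Let $\xi=(\eta,\zeta)$ be a pair of occupation configurations. The canonical purification of the Gibbs state is the unit vector

$$
\Psi(\xi)=Z^{-1/2}\langle\zeta|e^{-\beta H/2}|\eta\rangle\ge0 .
$$

Let $S_A$ be its von Neumann entanglement entropy between the variables $\xi_A$ and $\xi_B$. By monotonicity under partial traces, the mutual information $I(A:B)$ of the Gibbs state is at most $2S_A$. Its entanglement of formation is at most $S_A$.

### 2.3 Local occupation numbers

Every Gibbs state satisfies the energy–entropy inequality [16]

$$
\beta\langle X^\dagger[H,X]\rangle\ge\langle X^\dagger X\rangle\log\frac{\langle X^\dagger X\rangle}{\langle XX^\dagger\rangle}.
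$$

For $X=b_x$ the right side is at least $-1$. With $\bar n=\max_y\langle n_y\rangle$, this gives

$$
\langle n_x(n_x-1)\rangle\le(2dJ+|\mu_0|)\bar n+1 .
$$

At a maximizing site the left side is at least $\bar n(\bar n-1)$. Therefore

$$
\langle n_x\rangle+\langle n_x^2\rangle\le C\qquad\text{for all }x. \tag{1}
$$

The argument remains valid if $v$ is lowered by a bounded amount. Hence lowering the potential by $\varepsilon\le C$ on a set $\mathcal C$ increases $\log Z$ by at most $C\beta\varepsilon|\mathcal C|$.

## 3. Entanglement across the phase diagram

For a nonempty region with $|A|\le V/2$, set $R=\min\{\beta,|A|^{1/d}\}$. Put $\lambda_r=2\log r/r$. Let $\kappa_R$ be the arithmetic mean of $\kappa(\lambda_r)$ over the powers of two with $2\le r\le R$, and set $\kappa_R=0$ if $R<2$.

**Theorem 1.** *For every such region and every potential,*

$$
\frac1V\sum_{y\in\Lambda}S_{A+y}\le C(1+\kappa_R)\,|\partial A|\,\log^3(2+R). \tag{2}
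$$

*Moreover, $\int_{-\infty}^{\mu_0}\kappa_R\,d\mu\le C$.*

The last assertion is immediate, since the integral of each $\kappa(\lambda)$ is at most $p'(\mu_0+1)\le C$. Thus, after averaging over any unit interval of chemical potentials, Eq. (2) holds with no assumption on the compressibility.

**Finite temperature –** For the homogeneous gas the average over translations is unnecessary. For regions of any size and shape we obtain

$$
I(A:B)\le C(1+\kappa_R)\,|\partial A|\log^3(2+\beta).
$$

The same bound holds for the entanglement of formation.

**Ground states –** Take $v=0$ and $J>0$. By the Perron–Frobenius theorem, the ground state $\Omega$ is unique except at level crossings between particle-number sectors. These form a countable set of chemical potentials. Away from them, $\Psi\to\Omega\otimes\Omega$ as $\beta\to\infty$.

Next let $L\to\infty$ along a subsequence on which the pressure and the reduced ground states converge. The limiting pressure is convex, so it is twice differentiable at almost every $\mu$. At such a point $\sup_\lambda\kappa(\lambda)<\infty$. For fixed $A$, only finitely many values of $\lambda$ enter Eq. (2), and the entropy is lower semicontinuous. Hence the ground-state entropy obeys

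$$
S(A)\le C_\mu\,|\partial A|\log^3(2+|A|)\qquad\text{for all finite }A\subset\mathbb Z^d. \tag{3}
$$

This holds at every $J/U$ for almost every $\mu$. No gap, condensate or small parameter is assumed.

### 3.1 The influence of the trap

The next two results hold at every $\mu$ and require neither averaging nor a bound on the compressibility. Their constants are independent of $\beta$, so they also apply to ground-state energies.

Given two potentials $v,v'\ge0$ and a region $D$, let $v_+$ equal $v$ on $D$ and $v'$ elsewhere. Let $v_-$ be the opposite combination.

**Theorem 2.** *Let $r\ge2$ be an integer and let $\mathcal C$ be the set of sites within distance $r+2$ of $\partial D$. Then*

$$
|F(v)+F(v')-F(v_+)-F(v_-)|\le C|\mathcal C|\frac{\log^2r}{r^2}+C\sum_{x\in\mathcal C}|v_x-v'_x|. \tag{4}
$$

The potentials may differ by any amount outside the collar $\mathcal C$. In a chain, for example, two impurities of arbitrary strength at distance $r$ have interaction free energy $O(\log^2r/r)$.

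Let $f(\mu)$ be the free energy per site of the same torus at $v=0$.

**Theorem 3.** *Let $L$ and $r$ be powers of two with $2\le r\le L/2$. If $|v_x-v_y|\le g$ on every bond, then*

$$
\frac1V\Big|F(v)-\sum_xf(\mu-v_x)\Big|\le C\Big(gr+\frac{\log^2r}{r^2}\Big). \tag{5}
$$

For a trap with $g=O(1/L)$, the LDA error per site is therefore $O((\log L/L)^{2/3})$. This includes traps that contain both superfluid and Mott shells. The standard decomposition into independent boxes gives $gr+1/r$, and hence only $O(L^{-1/2})$.

## 4. Theoretical tools

The method combines several established ideas. Exchanging paths between two copies is the mechanism of the switching lemma [17] and of double-dimer loops [18]. Loops that reverse their time direction are familiar from quantum spin systems [19]. The imaginary gauge fields of Sec. 4.2 follow Ref. [20]. Bounding entanglement through a sum of norms of product vectors is also the approach of Ref. [13]. Section 4.7 imitates the chessboard argument [21]. The versions needed here are derived below.

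### 4.1 Loops of two copies

Regard two independent copies as one gas with colors $1$ and $2$. Let $\mathbf H$ be its Hamiltonian and $s_x=n_x+n'_x$ its total occupation. The interaction on a site is $\frac12s_x(s_x-1)-n_xn'_x$.

In first quantization, two bosons on the same site have a symmetric color wave function. On the symmetric subspace the interaction is therefore

$$
\sum_{i<j}\delta_{x_i,x_j}(1-\Pi_{ij}),\qquad
\Pi=\tfrac12\big(|12\rangle+|21\rangle\big)\big(\langle12|+\langle21|\big).
$$

Expand $e^{-\beta\mathbf H}$ in the hopping and in $\Pi$. The result is a sum over diagrams of world lines on $\Lambda\times(\mathbb R/\beta\mathbb Z)$. Each hop has weight $J\,dt$. Each vertex $\Pi$, called a *turn*, has weight $dt/2$. The remaining factor is

$$
\exp\Big\{-\int dt\sum_x\big[\tfrac12s_x(s_x-1)+(v_x-\mu)s_x\big]\Big\}.
$$

All weights are nonnegative and independent of the colors. At a turn, the two incoming lines must have opposite colors, and so must the two outgoing lines. Join the incoming pair and join the outgoing pair. The diagram then becomes a collection of loops, each with two admissible colorings. We orient color $1$ forward and color $2$ backward in time.

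A connected part of a loop is called an *arc*. Flipping the colors on an arc reverses its orientation and preserves the weight, except that a color change is created at each end. If the copies have different potentials, this remains true wherever the potentials agree.

Let $\mathbb P$ and $\mathbb E$ refer to the normalized measure on colored diagrams. We need one further property. Given the occupation trajectories of both colors, the weight does not depend on which particular atoms take part in a hop or a turn. The turns thus form Poisson processes of intensity $n_xn_x'$, and each hop or turn selects its lines uniformly among those of the required color on its site. In particular, summing over turns restores two independent Bose–Hubbard world-line measures, and the loop structure is generated from them by independent local choices.

### 4.2 Counting long arcs

**Arcs that are long in space –** Suppose the two potentials agree on a set $\mathcal C$. Assign numbers $\theta_{xy}=-\theta_{yx}\in\{0,\pm1\}$ to the bonds inside $\mathcal C$. Consider arcs in $\mathcal C$ that begin and end with a hop. The *span* of such an arc is the oriented sum of $\theta$ over its other hops. Let $M_\theta$ be the largest number of disjoint arcs with absolute span at least $r$, where $r\ge2$. We claim that

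$$
\mathbb EM_\theta\le C\beta|\mathcal C|\frac{\log r}{r^2}. \tag{6}
$$

Inside $\mathcal C$, replace the amplitude of the hop $x\to y$ by the color matrix

$$
J\big(e^{a\theta_{xy}\sigma^z}+h\sigma^x\big),\qquad h=r^{-2},\quad a=\frac{3\log r}{r-1}.
$$

Let $\mathbf Z_{a,h}$ be the resulting partition function, and $\mathbf Z$ the original one. An original diagram acquires the factor $e^{aW}$, where $W$ is the total oriented sum of $\theta$.

Choose a family of $M_\theta$ disjoint arcs using only the uncolored diagram. Let $M_-$ of them have negative span. Flipping one of these multiplies the weight by at least $h^2e^{2a(r-1)}=r^2$. The color changes identify which arcs were flipped, so different choices give different terms. Consequently

$$
\mathbf Z_{a,h}/\mathbf Z\ge\mathbb E\big[e^{aW}(1+r^2)^{M_-}\big].
$$

For an upper bound we use the matrix inequality $|\operatorname{tr}e^X|\le\operatorname{tr}e^{(X+X^\dagger)/2}$ [22] in each sector of fixed total particle number. The Hermitian part of the modified Hamiltonian is at least

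$$
\mathbf H-2dJ(\cosh a-1+h)\sum_{x\in\mathcal C}s_x .
$$

By Sec. 2.3, $\log(\mathbf Z_{a,h}/\mathbf Z)\le C\beta|\mathcal C|(a^2+h)$. Now apply Jensen's inequality, repeat with $-a$, and add. The terms $\pm a\,\mathbb EW$ cancel, and Eq. (6) follows.

**Arcs that are long in time –** Let the copies be identical and take $2\le r\le\beta/2$. Cut the loops at times $0$ and $r$. Let $k_+$ and $k_-$ count the upward and downward arcs that cross this slab. The particle numbers of the copies satisfy $N-N'=k_+-k_-$.

Set $h=1/r$ and $\lambda=\lambda_r$. Let $E_h$ apply $1+h\sigma^x$ to every particle, and define

$$
T_\lambda=\operatorname{tr}\big[E_h\,e^{-r[\mathbf H-\lambda(N-N')]}\,E_h\,e^{-(\beta-r)\mathbf H}\big].
$$

Flipping a downward crossing arc gains the factor $h^2e^{2\lambda r}=r^2$. As above,

$$
T_\lambda/Z^2\ge\mathbb E\big[e^{\lambda r(k_+-k_-)}(1+r^2)^{k_-}\big].
$$

In the sector with $n$ particles, $\|E_h\|\le e^{hn}$. Apply Hölder's inequality for traces in each sector, and then to the sum over sectors. With $\varepsilon=2h/\beta$, this yields

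$$
\log T_\lambda\le rV\big[p(\mu+\lambda+\varepsilon)+p(\mu-\lambda+\varepsilon)\big]+2(\beta-r)Vp(\mu+\varepsilon).
$$

Since $p'\le C$, we have $\log(T_\lambda/Z^2)\le rV\lambda^2\kappa(\lambda)+CVh$. Jensen's inequality for $\lambda$ and $-\lambda$ now gives

$$
\mathbb E(k_++k_-)\le C(1+\kappa(\lambda_r))\,V\frac{\log r}{r}. \tag{7}
$$

**Combining both estimates –** Call an arc *$r$-long* if its accumulated displacement is at least $2r$ in absolute value, either in time or in some spatial coordinate. Let $M(r)$ be the largest number of disjoint $r$-long arcs.

An arc that is long in direction $i$ contains one counted by Eq. (6), with $\mathcal C=\Lambda$ and $\theta$ the step in that direction. For the time direction, take $\lceil\beta/r\rceil$ slabs of length $r$ whose starting times are at most $r$ apart. An arc that is long in time crosses one of them. Therefore

$$
\mathbb EM(r)\le C(1+\kappa(\lambda_r))\,\beta V\frac{\log r}{r^2}. \tag{8}
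$$

### 4.3 A decomposition into product states

The vector $\Psi$ is a world-line integral over the strip $\Lambda\times[0,\beta/2]$. We separate the two ends of $A$ from those of $B$ by a surface that becomes coarser away from the ends of the strip.

Let $\tau(t)=\min\{t,\beta/2-t\}$. A time belongs to *level* $j\ge0$ if $2^j-1<\tau(t)\le2^{j+1}-1$. Let $Q_j(x)$ be the cube of radius $2^j-1$ around $x$, and define

$$
A_j=\{x:\ |A\cap Q_j(x)|>|Q_j(x)|/2\}.
$$

Thus $A_0=A$. Let $\mathcal A$ be the space-time region that equals $A_j$ at level $j$. Its boundary $\Sigma$ inside the strip consists of *walls*, formed by the bonds of $\partial A_j$, and *lids*, formed by the sites of $A_j\triangle A_{j+1}$ at a change of level.

Let $\ell=2^{j_*}$ be the smallest power of two for which $\ell-1\ge\beta/4$ or $|Q_{j_*}|\ge2|A|$. Levels $j\ge j_*$ are either absent or have $A_j=\emptyset$. Also $2\le\ell\le2+2R$.

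For $j<j_*$, let $\Gamma_j$ contain the sites of the walls at level $j$ and of the lids between levels $j$ and $j+1$. If $x\in\Gamma_j$, then $A$ and $B$ each fill a fraction at least $5^{-d}/2$ of the cube $Q^*$ of radius $2^{j+1}$ around $x$. The side $m$ of this cube is comparable to $2^j$.

Join every pair of sites of $Q^*$ by a path that adjusts one coordinate at a time. Each bond is used at most $Cm^{d+1}$ times, while at least $cm^{2d}$ paths cross $\partial A$. Hence $Q^*$ contains at least $c2^{j(d-1)}$ bonds of $\partial A$. Selecting a maximal disjoint family of such cubes shows that

$$
\Gamma_j\text{ is covered by at most }C|\partial A|\,2^{-j(d-1)}\text{ cubes of radius }2^{j+2}. \tag{9}
$$

In particular, $\Sigma$ lies within distance $\ell$ of $\partial A$ and has $\tau<\ell$.

For one copy, let $\gamma$ record all hops through the walls, with their times and directions, and all occupations on the lids. Write $d\gamma$ for Lebesgue measure on the times and counting measure on the discrete data. In the occupation basis the world-line weight is a product of local factors. Fixing $\gamma$ therefore decouples the two sides:

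$$
\Psi=\int d\gamma\,\Phi_\gamma,\qquad
\Phi_\gamma(\xi)=\phi_\gamma^{\rm in}(\xi_A)\,\phi_\gamma^{\rm out}(\xi_B)\ge0. \tag{10}
$$

The other half of the time circle contributes a factor $\Psi(\xi)$. Thus $(\xi,\gamma)$ has probability density $\Psi(\xi)\Phi_\gamma(\xi)$.

### 4.4 From loops to the Schmidt spectrum

Enclose $\Sigma$ in the region

$$
\mathcal O=\{(x,t):\ \operatorname{dist}(x,\partial A)\le2\ell,\ \tau(t)\le2\ell\}.
$$

Lines enter and leave $\mathcal O$ through *ports*. A port is either a site at one of at most four fixed times, or an outgoing bond at a variable time. Give the former counting measure and the latter measure $J\,dt$. The total measure of the ports is at most $C|\partial A|\ell^{d+1}$.

Cut the two-copy loops at the ports. Call a component inside $\mathcal O$ *active* if it meets $\Sigma$. The ends of active components are called *defects*, and their number is $k$. For a defect $e$, let $s_e$ be the total number of lines on the site, or the two sites, of its port. Define the total cost

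$$
Y=\sum_e\log\big(\ell^{2d+2}s_e^3\big).
$$

We shall prove

$$
S_A\le C\big(|\partial A|+\mathbb EY\big). \tag{11}
$$

**Truncation –** Write $Y=Y_{\rm in}+Y_{\rm out}$, according to the side of $\Sigma$ on which a defect lies. Whether an end is a defect can be decided without crossing $\Sigma$. By Eq. (10) and the local description in Sec. 4.1, the law of $Y_{\rm in}$ given the data $(\xi,\gamma)$ of the first copy depends only on $(\xi_A,\gamma)$. The analogous statement holds for $Y_{\rm out}$.

For $K>0$, retain $\phi_\gamma^{\rm in}(\xi_A)$ only where

$$
\mathbb P(Y_{\rm in}>K\mid\xi_A,\gamma)\le\tfrac14 ,
$$

and truncate $\phi_\gamma^{\rm out}$ in the same way. The resulting vector $\Phi_{\gamma,K}$ is still a product. Set $\Psi_K=\int d\gamma\,\Phi_{\gamma,K}$. Since $0\le\Psi_K\le\Psi$, Markov's inequality gives

$$
\|\Psi-\Psi_K\|^2\le\langle\Psi,\Psi-\Psi_K\rangle\le8\,\mathbb P(Y>K). \tag{12}
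$$

On the retained configurations, $\mathbb P(Y\le2K\mid\xi,\gamma)\ge\frac12$.

**Switching –** Let $\mathcal W(\xi,\gamma;\xi',\gamma')$ be the weight, divided by $Z$, of two-copy strip diagrams with the indicated data and $Y\le2K$. Then

$$
\Phi_{\gamma,K}(\xi)\le2\sum_{\xi'}\Psi(\xi')\int d\gamma'\,\mathcal W(\xi,\gamma;\xi',\gamma'). \tag{13}
$$

Flip every active component. This exchanges $\gamma$ and $\gamma'$, because every line through $\Sigma$ is flipped. The data $\xi,\xi'$ are unchanged if we insert a color change at each defect. The operation is injective and preserves weights, since activity depends only on the uncolored diagram.

A color change annihilates an atom of one copy and creates an atom of the other. Label it by $w$, which specifies its port, its direction and the integer $s=s_e$. Its operator is bounded entrywise by $O_w\otimes O'_w$. Each factor is a creation or annihilation operator truncated to occupations at most $s$, and has norm at most $\sqrt s$.

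Let $\nu$ be the port measure combined with counting measure on directions and on $s\ge1$. For a list $\mathbf w=(w_1,\dots,w_m)$, let $\Phi_\gamma^{\mathbf w}$ and $\widetilde\Phi_\gamma^{\mathbf w}$ be the single-copy integrals with insertions $O_{w_i}$ and $O'_{w_i}$, respectively. Insertions at equal times are applied in the order of the list. Dropping all other restrictions on the flipped diagram, we obtain

$$
\mathcal W\le\sum_{m\ge0}\frac1{m!}\int_{\text{cost}\le2K}\nu^m(d\mathbf w)\,
\Phi_{\gamma'}^{\mathbf w}(\xi)\,\widetilde\Phi_\gamma^{\mathbf w}(\xi'). \tag{14}
$$

The factor $1/m!$ accounts for the orderings of the $m$ defects.

Denote the integrals of these vectors over $\gamma$ by $\Psi^{\mathbf w}$ and $\widetilde\Psi^{\mathbf w}$. Each is $Z^{-1/2}$ times a product of propagators of total duration $\beta/2$, interrupted by the insertions. Hölder's inequality for Schatten norms bounds both of their norms by $\prod_i\sqrt{s_i}$.

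Insert Eq. (14) into Eq. (13), take the norm in $\xi$, and integrate over $\gamma$. Let $\|\cdot\|_1$ denote the sum of the Schmidt coefficients. Since $\Phi_{\gamma,K}$ is a product vector,

$$
\begin{aligned}
\|\Psi_K\|_1&\le\int d\gamma\,\|\Phi_{\gamma,K}\|\\
&\le2\sum_m\frac1{m!}\int_{\text{cost}\le2K}\nu^m(d\mathbf w)\,\|\Psi^{\mathbf w}\|\,\langle\Psi,\widetilde\Psi^{\mathbf w}\rangle\\
&\le2e^{2K}\exp\int\frac{\nu(dw)}{\ell^{2d+2}s^2}
\ \le\ 2e^{2K+C|\partial A|}.
\end{aligned}\tag{15}
$$

In the last line we bounded the cost restriction by $e^{2K-\text{cost}}$.

**Entropy –** Let $q_1\ge q_2\ge\dots$ be the Schmidt probabilities of $\Psi$, and let $\iota$ be a random index with this law. Keeping the largest $\lfloor\chi\rfloor$ Schmidt coefficients of $\Psi_K$ leaves a squared error of at most $\|\Psi_K\|_1^2/\chi$. Since Schmidt truncation is the optimal approximation of a given rank,

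$$
\sum_{i>\chi}q_i\le2\|\Psi-\Psi_K\|^2+2\|\Psi_K\|_1^2/\chi .
$$

For $\log\chi=5K+C'|\partial A|$, Eqs. (12) and (15) bound the right side by $16\,\mathbb P(Y>K)+8e^{-K}$. Integrating over $K$ shows that the mean of $\log\iota$ is at most $C(|\partial A|+\mathbb EY)$. Finally, comparison with the probability distribution $6/(\pi^2i^2)$ gives

$$
S_A\le2\sum_iq_i\log i+\log(\pi^2/6).
$$

This proves Eq. (11).

### 4.5 Counting the defects

We first remove the occupation numbers from the cost. For every $s\ge1$,

$$
\log s\le(2d+2)\log\ell+\ell^{-d-1}\sqrt s .
$$

Consider the sum of $\sqrt s$ over all lines passing through ports. Its mean per unit port measure is bounded. At a fixed-time port it equals $\langle s_x^{3/2}\rangle\le C$. For a hop $x\to y$ of the first copy, put $\hat s=s_x+s_y$. The mean is then

$$
\langle b_y^\dagger\sqrt{1+\hat s}\;b_x\rangle\le\langle n_y\rangle^{1/2}\langle n_x\hat s\rangle^{1/2}\le C
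$$

by Eq. (1), and likewise for the second copy. Consequently

$$
\mathbb EY\le C\log\ell\;\mathbb Ek+C|\partial A|. \tag{16}
$$

Now follow each active arc from a defect until just before it first meets $\Sigma$. These initial pieces are pairwise disjoint. Classify them by the level $j$ of the contact, assigning a lid to the smaller of its two levels.

For $j\le2$, their number is at most twice the number of lines crossing the corresponding walls and lids. By Eqs. (1) and (9), its mean is at most $C|\partial A|$.

For $3\le j<j_*$, put $r=2^{j-2}$. The definition of $j_*$ implies $r\le\beta/2$ and $r\le R$. The contact point is at least $2r$ away from every port, either in space or in time. The initial piece therefore contains an $r$-long arc that stays within distance $2r$ of the contact point.

By Eq. (9), these arcs lie in at most $C|\partial A|r^{-(d-1)}$ space-time boxes of side at most $Cr$. For each box, the space-time torus contains at least $c\beta V/r^{d+1}$ disjoint translates. Their combined number of disjoint $r$-long arcs is at most $M(r)$.

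The measure is invariant under time translations. After averaging over spatial translations of $A$, Eq. (8) thus bounds the mean count in one box by

$$
C\frac{r^{d+1}}{\beta V}\,\mathbb EM(r)\le C(1+\kappa(\lambda_r))\,r^{d-1}\log r .
$$

Each level contributes at most $C(1+\kappa(\lambda_r))|\partial A|\log r$. Summing over levels, the translation average of $\mathbb Ek$ is at most

$$
C(1+\kappa_R)\,|\partial A|\log^2(2+R).
$$

Together with Eqs. (11) and (16), this proves Theorem 1. ∎

### 4.6 Exchanging two potentials

By Eq. (1), replacing $v'$ by $v$ on $\mathcal C$ changes each free energy in Eq. (4) by at most $C\sum_{\mathcal C}|v_x-v_x'|$. We may therefore assume $v=v'$ on $\mathcal C$. Give color $1$ the potential $v$ and color $2$ the potential $v'$.

Set $u(x)=\min\{\operatorname{dist}(x,D),r+2\}$, and cut the loops at the two faces of the shell $\{1\le u\le r+1\}$. Let $M$ count the arcs that cross the shell. With $\theta_{xy}=u(y)-u(x)$, each has absolute span $r$. Equation (6) gives

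$$
\mathbb EM\le C\beta|\mathcal C|\log r/r^2 .
$$

Flip all lines beyond the outer face, together with all arcs in the shell that end on this face. This injective operation produces a diagram for the potentials $(v_+,v_-)$, with $M$ color changes on $\partial D$.

Let $\mathbf Z_h$ be the partition function for $(v_+,v_-)$ with hopping $J(1+h\sigma^x)$ on $\partial D$, where $h=r^{-2}$. Jensen's inequality and Sec. 2.3 yield

$$
Z(v)Z(v')\,h^{\mathbb EM}\le Z(v)Z(v')\,\mathbb Eh^M\le\mathbf Z_h\le Z(v_+)Z(v_-)\,e^{C\beta h|\mathcal C|}.
$$

Taking logarithms proves one direction of Eq. (4). Interchanging the two pairs of potentials proves the other. ∎

### 4.7 The local density approximation

Fix a direction $i$. Call a potential *$m$-symmetric* if it is invariant under reflection in all planes $x_i\in\frac12+m\mathbb Z$. It is then determined by its values on one slab of width $m$.

Let $w$ be $m$-symmetric, where $m$ is a power of two with $2r\le m\le L/2$, and suppose that it varies by at most $g$ on each bond. Let $w'$ be its reflection in the midplane of such a slab. Then $F(w')=F(w)$. Within distance $r+3$ of every midplane, $|w-w'|\le Cgr$.

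Apply Theorem 2 with $D$ the union of alternate slabs between these midplanes. The potentials $w_\pm$ are the $(m/2)$-symmetric extensions of the two halves of the original slab, and they obey the same bound $g$. Since $|\mathcal C|\le CVr/m$,

$$
\Big|F(w)-\tfrac12\big[F(w_+)+F(w_-)\big]\Big|\le CV\frac rm\Big(gr+\frac{\log^2r}{r^2}\Big).
$$

The same estimate with $m=L$ starts the procedure for a general potential. For this first step, use its reflection in the planes $x_i=\frac12$ and $x_i=\frac12+\frac L2$.

Iterate down to width $r$ in every direction. The errors form a geometric series. Up to $CV(gr+\log^2r/r^2)$, we find that $F(v)$ is the average of $F(v^Q)$ over a partition of $\Lambda$ into cubes $Q$ of side $r$. Here $v^Q$ is obtained by repeatedly reflecting $v|_Q$.

For each $x\in Q$, the potential $v^Q$ differs from the constant $v_x$ by at most $dgr$. Equation (1) gives

$$
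|F(v^Q)-Vf(\mu-v_x)|\le CVgr .
$$

Averaging over $x$ and $Q$ proves Theorem 3. ∎

## 5. Perspectives

The area law used in Ref. [3] for noncritical chains extends, up to logarithms, to gapless Bose–Hubbard gases in every dimension. The LDA is controlled by the same loop estimates. Several questions remain open.

The third power of the logarithm is probably not optimal. One factor counts length scales, one comes from counting long arcs, and one specifies the positions of defects. Conformal field theory predicts a single logarithm for superfluid chains [23], and no logarithmic factor is expected in higher dimensions.

Equation (3) may leave out a null set of chemical potentials, including points at which the compressibility diverges. In a trap, Theorem 1 controls an average over the position of the region. Furthermore, a von Neumann entropy bound alone does not guarantee a globally accurate tensor network [24]. For chains, exponential tails for the number of defects would supply the missing information.

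Finally, the proofs use positive world-line weights. The Fermi–Hubbard model and lattices with frustrated hopping require a different argument.
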